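\documentclass[12pt]{article}
\usepackage[textwidth=480pt,textheight=650pt,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rk}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title{Failure of mean-field behaviour for the \\ self-avoiding walk in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the nearest-neighbour strictly self-avoiding walk on $\Z^4$
does not have the critical behaviour known in dimensions $d\ge5$.
The walk on $\Z^4$ cannot both obey the mean-field law $c_n=O(\mu^n)$ and
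converge to Brownian motion, under any normalisation. Nor can it obey this
law and have a critical two-point function bounded by a multiple of
$|x|^{-2}$. We also prove that the amputated four-point function stays
bounded away from zero at the critical point if and only if $d\ge5$, and
that the same criterion decides whether three independent walks avoid each
other with uniformly positive probability. No small parameter is used.
The proof rests on a converse to the bubble condition and on an entropy
argument for the bi-infinite walk.
\end{abstract}

\section{Introduction and main result}

\subsection{Introduction}

Let $d\ge2$. By a \emph{walk} we always mean a nearest-neighbour
self-avoiding path $\omega=(\omega_0,\dots,\omega_n)$ in $\Z^d$. Its length
is $|\omega|=n\ge0$, and we also write $\omega$ for its set of vertices.
Let $\Scal$ be the set of finite walks with $\omega_0=0$. Let $c_n$ be the
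number of these of length $n$, let $c_n(x)$ count those which end at $x$,
and let $\mu=\lim c_n^{1/n}$. We set
\begin{equation}
 a_n=c_n\mu^{-n},\qquad p_n(x)=c_n(x)\mu^{-n},\qquad
 G(x)=\sum_{n\ge0}p_n(x),\qquad B=\sum_{x\in\Z^d}G(x)^2 .
\end{equation}
Thus $G$ is the critical two-point function and $B\in[1,\infty]$ is the
critical bubble diagram. Submultiplicativity gives $a_n\ge1$.

For $d\ge5$, Hara and Slade \cite{HS92} proved that $a_n$ has a finite
limit, that $B<\infty$, and that the scaling limit is Brownian motion.
Hara \cite{Hara08} proved that $G(x)$ is asymptotic to a multiple of
$|x|^{2-d}$. For $d=4$, the Brownian limit and the decay of $G$ are predicted
to persist, but $a_n$ should grow like $(\log n)^{1/4}$ (see \cite{MS93}).
The logarithm is attributed to an effective coupling constant which tends
slowly to zero at large scales.

Bauerschmidt, Brydges and Slade justified this picture for the
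susceptibility and two-point function of the continuous-time weakly
self-avoiding walk with small repulsion \cite{BBS-log,BBS-two}. There the
coupling constant approaches a non-hyperbolic fixed point, along the flow
constructed in \cite{BBS-flow}. The strictly self-avoiding walk does not start
near that fixed point. To our knowledge, it has not been ruled out that it
behaves in four dimensions exactly as it does in five. We rule this out.

\subsection{Effective coupling constant}

For $t>0$, let
\begin{equation}
 w(\omega)=\mu^{-|\omega|},\qquad w_t(\omega)=e^{-t|\omega|}w(\omega),\qquad
 \chi(t)=\sum_{\omega\in\Scal}w_t(\omega).
\end{equation}
The susceptibility $\chi(t)$ is finite and at least $1/t$. Let $P_t$ be the
probability measure $w_t/\chi(t)$ on $\Scal$. The difference set
$\omega-\omega'=\{\omega_i-\omega'_j\}$ consists of the translations which
make $\omega'$ intersect $\omega$. Its cardinality $|\omega-\omega'|$ is the
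volume excluded by one polymer to the other, and its mean is twice the second
virial coefficient. We define
\begin{equation}
 g(t)=\frac1{\chi(t)^4}\sum_{\omega,\omega'\in\Scal}
 w_t(\omega)w_t(\omega')\,|\omega-\omega'| .
\end{equation}
Up to its sign and a combinatorial factor, $g(t)$ is the amputated four-point
function at zero momentum. It is a non-perturbative counterpart of the running
coupling constant of \cite{BBS-flow}, and for $d=4$ it is predicted to be of
order $1/|\log t|$.

A \emph{star} is a triple of walks in $\Scal$, any two of which meet only at
the origin. Let $\pi_n$ be the probability that three independent uniform
$n$-step walks form a star.

\subsection{Main result}

We refer to the following condition as the \emph{mean-field law}:
\begin{equation}\label{e:MF}
 A=\sup_{n\ge0}\,c_n\mu^{-n}<\infty. \tag{MF}
\end{equation}
It is equivalent to $\chi(t)=O(1/t)$ as $t\downarrow0$
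(Lemma~\ref{lem:bounded}).

\begin{theorem}\label{thm:coupling}
For $d\ge2$, the following are equivalent:
\[
 \text{\rm(i)}\ \inf_{0<t\le1}g(t)>0,\qquad
 \text{\rm(ii)}\ \inf_n\pi_n>0,\qquad
 \text{\rm(iii)}\ B<\infty,\qquad
 \text{\rm(iv)}\ d\ge5 .
\]
Moreover, if $d\le4$ and \eqref{e:MF} holds, then $g(t)\to0$ as
$t\downarrow0$, $\pi_n\to0$, and two independent uniform $n$-step walks obey
$E|\omega-\omega'|=o(n^2)$.
\end{theorem}

The second theorem concerns $d=4$ and the following three properties, each of
which is predicted to hold.
\begin{enumerate}[(B1)]
\item There is $C$ such that $G(x)\le C(1+|x|)^{-2}$ for all $x$.
\item There is $C$ such that $c_n(x)\le Cn^{-2}c_n$ for all $x$ and $n\ge1$.
\item There are $R_n>0$ such that, for the linearly interpolated uniform
$n$-step walk, $(\omega_{nu}/R_n)_{0\le u\le1}$ converges in law in
$C([0,1],\R^4)$ to standard Brownian motion.
\end{enumerate}

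\begin{theorem}\label{thm:four}
Let $d=4$. The mean-field law is incompatible with each of {\rm(B1)},
{\rm(B2)} and {\rm(B3)}. That is, any one of these implies
\[
 \limsup_{n\to\infty}c_n\mu^{-n}=\infty,\qquad
 \limsup_{t\downarrow0}\,t\chi(t)=\infty .
\]
In particular, the statement of the Hara--Slade theorem is false for $d=4$.
\end{theorem}

\begin{rk}
The theorems fall short of the full prediction in three ways. We prove none of
(B1--B3), so we do not prove unconditionally that $a_n$ is unbounded. Without
\eqref{e:MF}, we obtain the vanishing of $g(t)$ and $\pi_n$ only along a
sequence. Finally, we obtain no rates, and in particular not the exponent
$\frac14$.
\end{rk}

That $B<\infty$ implies \eqref{e:MF} goes back to Bovier, Felder and
Fr\"ohlich \cite{BFF84}; see \cite[Section~1.5]{MS93}. The implication from
(ii) to (iii) is a converse to this bubble condition. The closest results that
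we know concern the Ising and $\varphi^4$ models. Aizenman and Duminil-Copin
\cite{ADC21} improved the tree diagram bound in four dimensions by a negative
power of the bubble diagram, and Duminil-Copin and Panis \cite{DP24} proved
that the bubble diagram diverges for $d=3,4$. Those proofs use random currents
and reflection positivity, neither of which is available here.

For the strictly self-avoiding walk on $\Z^d$ with $d\le4$, known results
include upper bounds on $a_n$ \cite{HW62}, recently much improved for $d=2$
\cite{Lu26}, and sub-ballisticity \cite{DH13,APPP26}. These are all compatible
with mean-field behaviour. The recent method of \cite{DMPS26}, like the lace
expansion, applies above four dimensions.

Throughout, $C$ and $c$ denote positive constants which may change from line
to line.

\section{Cutting and gluing}

This section collects elementary inequalities. To \emph{cut} a walk is to split
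it into consecutive parts and forget that the parts avoid each other. This
gives an upper bound, such as $p_{m+n}\le p_m*p_n$.

\subsection{Stars}

For $a\in\Scal$, let $\tau_t(a)$ be the probability that $(a,\eta,\eta')$ is a
star, when $\eta,\eta'$ are independent with law $P_t$. Let
\begin{equation}
 q(t)=\sum_{a\in\Scal}P_t(a)\tau_t(a),\qquad
 \Gamma_t(x)=\sum_{a:0\to x}w_t(a)\tau_t(a).
\end{equation}
The function $\Gamma_t$ is even, and $q(t)$ is the probability that three
independent walks with law $P_t$ form a star. For $0\le s\le|\omega|$, let
$\omega^s=(\omega_{s-i}-\omega_s)_{0\le i\le s}$ be the past of $\omega$ seen
from time $s$.

\begin{lemma}\label{lem:star}
For all $t>0$ we have $g(t)\le q(t)$ and $\|\Gamma_t\|_2\le1$. Also, for every
$\omega\in\Scal$ of length $n$,
\begin{equation}\label{e:cap}
 \Big(\sum_{s=0}^n\tau_t(\omega^s)\Big)
 \Big(\sum_{s,s'=0}^n\Gamma_t(\omega_s-\omega_{s'})\Big)
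 \ge\tfrac12q(t)^4(n+1)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Given $\gamma\in\Scal$ and $v\in\omega-\gamma$, let $s$ be the first time that
$\omega$ visits $\gamma+v$. Seen from $\omega_s$, the two halves of $\gamma+v$
form a star with $\omega^s$. This correspondence is bijective, so
\begin{equation}\label{e:firsthit}
 \sum_{s=0}^n\tau_t(\omega^s)
 =\chi(t)^{-2}\sum_{\gamma\in\Scal}w_t(\gamma)|\omega-\gamma| .
\end{equation}
We multiply by $\chi(t)^{-2}w_t(\omega)$, sum over $\omega$, and cut at $s$,
to obtain $g\le q$.

By Jensen's inequality, $\chi(t)^2\|\Gamma_t\|_2^2$ is at most the total
$w_t$-weight of the quadruples $(a,a',\eta,\eta')$ such that $a,a'$ have the
same endpoint and both $(a,\eta,\eta')$ and $(a',\eta,\eta')$ are stars. Let
$\gamma$ be the reversal of $a$ followed by $\eta$, and let $\gamma'$ be the
reversal of $a'$ followed by $\eta'$. These are walks with a common starting
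point, and their junction is the last vertex of $\gamma$ that lies on
$\gamma'$. The quadruple is therefore determined by the pair
$(\gamma,\gamma')$, considered up to translation. Hence the total weight is at
most $\chi(t)^2$.

To prove \eqref{e:cap}, let
$\theta_i=\tau_t(\gamma[i,|\gamma|]-\gamma_i)\le1$ and
$Z(\gamma,v)=\sum_{s,i}\theta_i1_{\omega_s=\gamma_i+v}$. We give the pair
$(\gamma,v)$ the mass $\chi(t)^{-2}w_t(\gamma)$. The probability that a single
$P_t$-walk meets $a$ only at $0$ is at least $\tau_t(a)$, so
\[
 \int Z\ge(n+1)\sum_aP_t(a)\tau_t(a)^2\ge(n+1)q(t)^2 .
\]
For $i\le i'$ we have $\theta_i\theta_{i'}\le\tau_t(\gamma[i,i']-\gamma_i)$.
Cutting $\gamma$ at $i$ and $i'$ thus gives
$\int Z^2\le2\sum_{s,s'}\Gamma_t(\omega_s-\omega_{s'})$. The mass of $\{Z>0\}$
is at most \eqref{e:firsthit}, and the Cauchy--Schwarz inequality gives
\eqref{e:cap}.
\end{proof}

\subsection{The mean-field law}

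Let $s_n=a_n^3\pi_n$ be the total $w$-weight of the stars with three arms of
length $n$, and let $s_*=\inf_ns_n$. Let $v(m,n)$ be the sum of
$w(\omega)w(\omega')|\omega-\omega'|$ over $\omega,\omega'\in\Scal$ of lengths
$m,n$. The probability that two independent $P_t$-walks meet only at $0$ is
\begin{equation}\label{e:q2}
 q_2(t)=\chi(t)^{-2}\sum_{n\ge0}(n+1)a_ne^{-tn}
 =\frac{d}{dt}\frac1{\chi(t)}+\frac1{\chi(t)} .
\end{equation}

\begin{lemma}\label{lem:bounded}
\begin{enumerate}[\rm(i)]
\item \eqref{e:MF} is equivalent to $\chi(t)=O(1/t)$. It holds if
$\inf_{t\le1}q(t)>0$ or if $\inf_n\pi_n>0$.
\item Under \eqref{e:MF}, we have $q(t)\ge A^{-6}s_*$ for all $t$,
$\limsup_{t\downarrow0}q(t)\le s_*$, and $\limsup_ns_n\le A^3s_*$.
\item Under \eqref{e:MF}, if $q(t)\to0$ then
$\sum_{m,n\le N}v(m,n)=o(N^4)$ and $v(n,n)=o(n^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Clearly \eqref{e:MF} implies $\chi(t)=O(1/t)$. The converse follows from
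\[
 (n+1)\sqrt{a_n}\le\sum_{j=0}^n\sqrt{a_ja_{n-j}}\le\sum_{j=0}^na_j
 \le e\chi(1/n).
\]
If $q$ is bounded below then so is $q_2$, and integration of \eqref{e:q2}
gives $\chi(t)=O(1/t)$. If $\pi_n\ge\delta$ for all $n$, then
$a_{2n}\ge\delta a_n^2$ and hence $\delta a_{2^kn}\ge(\delta a_n)^{2^k}$.
Since $a_m^{1/m}\to1$, this forces $a_n\le1/\delta$.

(ii) By cutting, $s_n$ is at most $A^3$ times the weight of the stars with any
prescribed arm lengths $n_1,n_2,n_3\le n$. This gives the first and third
claims. The second follows from
$q(t)\le s_n+3\chi(t)^{-1}\sum_{m<n}a_m$.

(iii) The sum is at most $e^2\chi(1/N)^4g(1/N)$, and $g\le q$. If we cut both
walks and average over the two cutting times, we obtain
$v(n,n)\le4A^2(n+1)^{-2}\sum_{i,j\le n}v(i,j)$.
\end{proof}

\subsection{Walks in a potential}

For $U:\Z^d\to[0,1]$, let
$U(\omega)=\frac12\sum_{i=1}^{|\omega|}(U(\omega_{i-1})+U(\omega_i))$ and
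\[
 w_U(\omega)=e^{-U(\omega)}w(\omega),\qquad
 G_U(x,y)=\sum_{\omega:x\to y}w_U(\omega).
\]
This agrees with $w_t$ when $U$ is the constant $t$. We regard $G_U$ as a
symmetric matrix, functions as diagonal matrices, and inequalities as
entrywise.

\begin{lemma}\label{lem:glue}
\begin{enumerate}[\rm(i)]
\item $G_U\le G_{U'}+2G_{U'}(U'-U)_+G_U$, and the transposed inequality also
holds.
\item $G_{U+s}G_U\le2Bs^{-1}G_U$ for $0<s\le1$.
\item Let $Y\subset\Z^d$, and let $T(u)$ be the total $w_U$-weight of the walks
which pass through $u$ and have both endpoints in $Y$. Then
\[
 \Big(\sum_{y\in Y}G_U(x,y)\Big)^2\le\sum_uG_U(x,u)^2\,T(u).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For real $s\in[0,n]$, let $\omega(s)$ be the position at the nearest
integer time. Then
\[
 e^{-U(\omega)}-e^{-U'(\omega)}
 =\int_0^ne^{-\int_0^sU'(\omega(u))du}\,(U'-U)(\omega(s))\,
 e^{-\int_s^nU(\omega(u))du}\,ds .
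\]
Rounding $s$ costs at most a factor $e^{1/2}<2$, and we cut at the rounded
time.

(ii) Given $\omega:x\to u$ and $\omega':u\to y$, let $\omega_i$ be the first
vertex of $\omega$ on $\omega'$. Follow $\omega$ up to $\omega_i$ and then
follow $\omega'$. The result is a walk from $x$ to $y$. The two unused parts
contribute at most $B$ when summed over $u$, and $\sum_{i\ge0}e^{-si}\le2/s$.

(iii) Given two walks from $x$ to $Y$, let $u$ be the last vertex of the first
that lies on the second. Their parts after $u$ together form a walk through
$u$.
\end{proof}

Part (i) is a Simon--Lieb inequality \cite{Simon80,Lieb80}, and parts
(ii--iii) are versions of the classical bubble inequality.

\section{Proof of main result}

\subsection{Proof strategy}

We assume mean-field behaviour and derive a contradiction, by means of three
propositions.

\begin{prop}\label{prop:converse}
If \eqref{e:MF} holds and $\limsup_{t\downarrow0}q(t)>0$, then $B<\infty$.
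\end{prop}

By Lemma~\ref{lem:star}, the walks which easily extend to a star have a finite
bubble diagram. The inequality \eqref{e:cap} shows that an arbitrary walk
contains many such walks, unless it has large energy, and the energy is in turn
controlled by the bubble diagram. We close this circle with a Gronwall
argument. The use of stars, and of first and last intersections, follows
Lawler's treatment of simple random walk \cite{Lawler91}.

\begin{prop}\label{prop:bubble}
If $B<\infty$, then $d\ge5$.
\end{prop}

The point is to exclude superdiffusive behaviour. As in the fluctuation theory
of random walks \cite[Chapter~XII]{Feller71}, a large displacement means that
there are many half-space walks. If $B<\infty$, then two half-space walks can be
joined at their lowest points, and this produces too many walks.

\begin{prop}\label{prop:third}
Let $d=4$, and assume \eqref{e:MF} and one of {\rm(B1--B3)}. Then $q(t)$ does
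not tend to $0$ as $t\downarrow0$.
\end{prop}

The mean-field law says that two arms avoid each other with positive
probability, and we need a third. The possible obstruction is a hidden
orientation of long walks, such that only oppositely oriented arms can avoid
each other. This really occurs for $d=1$. We encode the orientation in the tail
$\sigma$-field, using the entropy method for random walks on groups
\cite{KV83}. We then show that a reversal of orientation costs less than the
entropy of its position, in the spirit of Thouless's argument for
one-dimensional spin systems \cite{Thouless69}.

The propositions are proved in
Sections~\ref{sec:converse}--\ref{sec:third}.

\subsection{Reduction to the three propositions}

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
By \cite{HS92}, (iv) implies (iii), and Proposition~\ref{prop:bubble} is the
converse.

Assume (iii). Lemma~\ref{lem:glue}(iii) with $Y=\Z^d$ gives $q_2(t)\ge1/B$. Let
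$Z=|\omega\cap(\omega'+v)|$, and give $(\omega,\omega',v)$ the mass
$\chi(t)^{-4}w_t(\omega)w_t(\omega')$. Then $\int Z=q_2(t)^2$, and cutting gives
$\int Z^2\le4B$. The set $\{Z>0\}$ has mass $g(t)$, so $g(t)\ge1/(4B^5)$. This
is (i).

Since $g\le q$, each of (i) and (ii) implies \eqref{e:MF}, by
Lemma~\ref{lem:bounded}(i). Under \eqref{e:MF} we have
$\pi_n\le s_n\le A^3\pi_n$. Lemma~\ref{lem:bounded}(ii) therefore shows that (i)
implies (ii), and that (ii) implies $\inf q>0$. The latter gives (iii), by
Proposition~\ref{prop:converse}.

Finally, if $d\le4$ and \eqref{e:MF} holds, then $q(t)\to0$ by
Propositions~\ref{prop:converse} and \ref{prop:bubble}. The remaining
assertions follow from $g\le q$ and Lemma~\ref{lem:bounded}(ii--iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
We have just seen that \eqref{e:MF} implies $q(t)\to0$. Under any of (B1--B3),
this contradicts Proposition~\ref{prop:third}. The statement about $\chi$
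follows from Lemma~\ref{lem:bounded}(i).
\end{proof}

\section{Proof of Proposition~\ref{prop:converse}}\label{sec:converse}

Choose $t_k\downarrow0$ with $q(t_k)\ge\delta>0$, such that $\tau_{t_k}\to\tau$
and $\Gamma_{t_k}\to K$ pointwise. Let $\Gamma^{(s)}(x)$ be the sum of
$w(a)\tau(a)$ over $s$-step walks $a:0\to x$, and let
$\Gamma=\sum_s\Gamma^{(s)}$. By Fatou's lemma and Lemma~\ref{lem:star}, we have
$\Gamma\le K$ and $\|K\|_2\le1$. Also $K(0)\ge\delta$. With $c_0=\delta^4/2$,
every $\omega\in\Scal$ obeys
\begin{equation}\label{e:cap2}
 \Ecal(\omega)\sum_s\tau(\omega^s)\ge c_0(|\omega|+1)^2,\qquad\text{where}\quad
 \Ecal(\omega)=\sum_{s,s'}K(\omega_s-\omega_{s'}).
\end{equation}
In this section, constants may depend on $A$, $\delta$, $\tau$ and $K$.

\subsection{Step 1. A recursion over scales}

For $j\ge0$, let $I_j=\{n:2^j\le n+1<2^{j+1}\}$, and define
\[
 D_j=\sum_{n\in I_j}p_n,\quad D_{\le j}=\sum_{i\le j}D_i,\quad
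 u_j=\|D_j\|_2,\quad S_j=\sum_{i\le j}2^{i-j}u_i,\quad
 E_j=\langle D_{\le j},K\rangle .
\]
Then $\|D_{\le j}\|_1\le A2^{j+1}$, the sequence $E_j\ge\delta$ is
nondecreasing, and $E_j-E_{j-1}\le u_j$.

Let $|\omega|\in I_j$ and $\rho>0$. If $\Ecal(\omega)\le\rho2^j$, then
$\sum_s\tau(\omega^s)\ge c_02^j/\rho$ by \eqref{e:cap2}. Since $\tau\le1$, at
least $c_02^j/(2\rho)$ of this sum comes from the window
\[
 W_j(\rho)=\{s:c_02^j/(2\rho)<s+1<2^{j+1}\}.
\]
Thus, in all cases,
\begin{equation}\label{e:split}
 1\le\frac{\Ecal(\omega)}{\rho2^j}1_{\Ecal(\omega)>\rho2^j}
 +\frac{2\rho}{c_02^j}\sum_{s\in W_j(\rho),\,s\le|\omega|}\tau(\omega^s).
\end{equation}
We multiply by $w(\omega)$, sum over the walks $\omega:0\to x$ with
$|\omega|\in I_j$, and take the $\ell^2$ norm in $x$. By cutting at $s$, the
second term contributes at most
$C\rho\|\sum_{s\in W_j(\rho)}\Gamma^{(s)}\|_2$.

Since $\omega$ is self-avoiding and $\|K\|_2\le1$, we have
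$\Ecal(\omega)\le(|\omega|+1)^{3/2}$. The first term of \eqref{e:split}
therefore vanishes for $\rho=3\cdot2^{j/2}$. This gives the preliminary bounds
\begin{equation}\label{e:apriori}
 u_j\le C2^{j/2},\qquad E_j\le C2^{j/2}.
\end{equation}
For general $\rho$, cutting at $s$ and $s'$ bounds the contribution of the first
term by
\[
 \frac2{\rho2^j}\|D_{\le j}*(KD_{\le j})*D_{\le j}\|_2
 \le\frac{4E_j}{\rho2^j}\sum_{i\le j}\|D_{\le i}\|_1u_i
 \le\frac{8AE_j}{\rho}S_j .
\]
We now take $\rho=64AE_j$, write $W_j$ for the corresponding window, and let
$y_j=\|\sum_{s\in W_j}\Gamma^{(s)}\|_2$. Then $u_j\le\frac18S_j+CE_jy_j$. Since
$S_j=u_j+\frac12S_{j-1}$, we obtain
\begin{equation}\label{e:rec}
 S_j\le\tfrac47S_{j-1}+CE_jy_j .
\end{equation}

\subsection{Step 2. Boundedness of the energy}

By \eqref{e:apriori}, the lower end of $W_j$ tends to infinity, so $y_j\to0$ by
dominated convergence. Then \eqref{e:rec} gives $S_j/E_j\to0$, and hence
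$E_j/E_{j-1}\to1$. Let
\[
 \ell_j=\log(2+E_j),\qquad\psi_j=E_j\sqrt{\ell_j}.
\]
These sequences are nondecreasing, with $\ell_j-\ell_{j-1}\to0$ and
$\psi_j/\psi_{j-1}\to1$.

If $s\in I_i\cap W_j$, then $0\le j-i\le C\ell_j$. As the increments of $\ell$
tend to $0$, this implies $j-i\le C\ell_i$. Thus
$\sum_{j:s\in W_j}\ell_j^{-1}\le C$ for every $s$, and
\[
 \sum_j\frac{y_j^2}{\ell_j}
 \le\sum_j\frac1{\ell_j}\sum_{s\in W_j}\langle\Gamma^{(s)},\Gamma\rangle
 \le C\|\Gamma\|_2^2<\infty .
\]
Division of \eqref{e:rec} by $\psi_j$ now shows that
$\sum_j(S_j/\psi_j)^2<\infty$.

For $j\ge2$, we cut at a time in $I_{j-2}$ and average over that time, to get
$D_j\le2^{2-j}D_{j-2}*(D_{j-1}+D_j)$. Hence $\|D_j\|_\infty\le C2^{-j}S_j^2$,
and this bound also holds for $j=0,1$. It follows that $\Phi=\sum_jD_j/\psi_j$
obeys
\[
 \|\Phi\|_2^2\le2\sum_j\frac{\|D_j\|_\infty}{\psi_j}
 \sum_{i\le j}\frac{\|D_i\|_1}{\psi_i}
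 \le C\sum_j\frac{S_j^2}{\psi_j^2}<\infty .
\]
Consequently,
\[
 \sum_{j\ge1}\frac{E_j-E_{j-1}}{\psi_{j-1}}\le C\langle\Phi,K\rangle<\infty .
\]
The left-hand side is at least
$\int_{E_0}^{\sup E_j}dx/(x\sqrt{\log(2+x)})$, so $E_j$ is bounded. Then
$\psi_j$ is bounded, and $G\le C\Phi\in\ell^2$. This proves
Proposition~\ref{prop:converse}. \qed

\section{Proof of Proposition~\ref{prop:bubble}}\label{sec:bubble}

Assume that $B<\infty$ and $d\le4$. In this section, $C$ and $c$ depend only on
$B$ and $d$.

\subsection{Step 1. Superdiffusivity}

The sequence $\sum_xp_n(x)e^{fx_1}$ is submultiplicative. Let $\eps(f)$ be its
exponential growth rate. The function $\eps$ is even and convex, with
$0\le\eps(f)\le|f|$. The sum $\chi(t,f)=\sum_xG_t(0,x)e^{fx_1}$ is finite for
$t>\eps(f)$, and by submultiplicativity it diverges as $t\downarrow\eps(f)$. For
$\eps(f)<t'<t\le1$, Lemma~\ref{lem:glue}(ii) gives
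$\chi(t,f)\chi(t',f)\le2B(t-t')^{-1}\chi(t',f)$. Therefore
\begin{equation}\label{e:tilt}
 \chi(t,f)\le\frac{2B}{t-\eps(f)}\qquad(\eps(f)<t\le1).
\end{equation}

We claim that
\begin{equation}\label{e:super}
 \eps(f)/f^2\to\infty\quad\text{as }f\downarrow0 .
\end{equation}
If not, there are $L$ and arbitrarily small $f>0$ with $\eps(f)\le Lf^2$. Take
$t=2Lf^2$ and $R=f^{-1}\log(16dB)$. By \eqref{e:tilt} and symmetry, the part of
$\chi(t)$ due to endpoints with $\|x\|_\infty>R$ is at most $1/(2t)$. Hence
$\sum_{\|x\|_\infty\le R}G(x)\ge1/(4Lf^2)$. But $G\in\ell^2$ implies that this
sum is $o(R^{d/2})$, which is $o(f^{-2})$. This proves \eqref{e:super}.

The rest of the section contradicts \eqref{e:super}. By minimising
$\eps(f)/f^2$ over a short interval $(0,f_*]$, we find arbitrarily large $r$ for
which
\begin{equation}\label{e:M}
 \eps(f)\ge Mf^2\quad(0<f\le1/r),\qquad\text{where }M=r^2\eps(1/r)>0 .
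\end{equation}
Let $\kappa=2M/r^2\le2/r$ and $t_0=\kappa/8$. For $0<t\le t_0$, define $f_t>0$
by $\eps(f_t)=t$. Convexity and \eqref{e:M} give
$1/(4r)\le f_{t_0}\le1/(2r)$ and $t\ge Mf_t^2$.

\subsection{Step 2. A soft wall}

Let $V(x)=\kappa1_{x_1\le0}$. For $u,y\in\Z$, and for a potential $U$ depending
only on $x_1$, let $S_U(u,y)=\sum_{x:x_1=y}G_U(ue_1,x)$. This is symmetric in
$u,y$. For $0<t\le t_0$, let
\[
 h_t(u)=\sum_{y\ge1}S_{V+t}(u,y).
\]
This function is nondecreasing in $u$, and $h_t\le\chi(t)\le2B/t$.

\begin{lemma}\label{lem:wall}
There is $\delta\in(0,1)$, depending only on $B$ and $d$, such that the
following holds for large $r$. With $k=\lfloor\delta r\rfloor$ and
$H_t=h_t(-k)$, for all $t\le t_0$ and $y\ge1$,
\begin{equation}\label{e:wall}
 1/f_t\le C\kappa rH_t,\qquad h_t(y)\le C(1+y/r)H_t .
\end{equation}
\end{lemma}

\begin{proof}
Define
\[
 \phi_t(y)=\kappa\sum_{u\le0}e^{|u|/2r}S_{V+t}(u,y),\qquad
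 F_t=\sum_{y\ge1}\phi_t(y)=\kappa\sum_{u\le0}e^{|u|/2r}h_t(u).
\]
Lemma~\ref{lem:glue}(i) with $U=V+t$ and $U'=\kappa$, and \eqref{e:tilt}, give
\begin{equation}\label{e:inside}
 h_t(u)\le\sum_{y\ge1}S_\kappa(u,y)(1+2\kappa h_t(y)),\qquad
 \sum_yS_\kappa(u,y)e^{y/r}\le\frac{4B}\kappa e^{u/r}.
\end{equation}
In particular, $F_t<\infty$.

We first bound $\phi_t$ from below. Let $f=f_t$ and $t'>t$. We apply
Lemma~\ref{lem:glue}(i), with $U=t'$ and $U'=V+t'$, to the function $e^{-fx_1}$.
For $y\ge1$ this gives
\[
 e^{-fy}\chi(t',f)\le\chi(t)+\kappa^{-1}\phi_t(y)+2\phi_t(y)\chi(t',f).
\]
Since $\chi(t',f)\to\infty$ as $t'\downarrow t$, we conclude that
\begin{equation}\label{e:flux}
 \phi_t(y)\ge\tfrac12e^{-f_ty},\qquad F_t\ge c/f_t\ge cr .
\end{equation}

Next we prove that
\begin{equation}\label{e:growth}
 h_t(y)\le C(r+y)F_t/M\qquad(y\ge1).
\end{equation}
Choose $s\le t_0$ with $f_s=1/(4r+y)$. If $s\ge2t$, then
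Lemma~\ref{lem:glue}(ii) gives $\sum_{y'\ge1}\phi_s(y')h_t(y')\le4BF_t/s$. By
\eqref{e:flux} and monotonicity, this sum is at least $ch_t(y)/f_s$. Thus
$h_t(y)\le Cf_sF_t/s\le CF_t/(Mf_s)$. If $s<2t$, then $f_s\le2f_t$ by convexity,
and \eqref{e:flux} gives
\[
 h_t(y)\le2B/t\le Cf_tF_t/t\le CF_t/(Mf_t)\le CF_t/(Mf_s).
\]
This proves \eqref{e:growth}.

By \eqref{e:flux}, $\kappa rF_t/M\ge c$. Insertion of \eqref{e:growth} into
\eqref{e:inside} therefore gives $h_t(u)\le Ce^{u/r}rF_t/M$ for $u\le0$. The
term of index $u$ in $F_t$ is thus at most $Cr^{-1}e^{-|u|/2r}F_t$. For small
$\delta$, the terms with $|u|<k$ or $|u|>r/\delta$ sum to at most $F_t/2$. By
monotonicity, the other terms sum to at most $C\kappa rH_t$. Hence
$F_t\le C\kappa rH_t$, and \eqref{e:wall} follows from \eqref{e:flux} and
\eqref{e:growth}.
\end{proof}

We now join two walks near the wall. Let $T$ be as in
Lemma~\ref{lem:glue}(iii), with $U=V+t$ and $Y=\{x:x_1\ge1\}$. Then $T(x)$ is a
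nondecreasing function of $x_1$ alone, and $T(x)\le h_t(x_1)^2$ by cutting. For
$\omega\in\Scal$ of positive length, let $n_y$ be the number of vertices of
$\omega+ye_1$ in the hyperplane $x_1=0$. Then
\[
 \tfrac12\kappa n_ye^{-V(\omega+ye_1)}
 \le e^{-V(\omega+(y+1)e_1)}-e^{-V(\omega+ye_1)} .
\]
The sum over $y$ telescopes, so $T(0)\le2\chi(t)/\kappa$. With $x^0=-ke_1$,
Lemma~\ref{lem:glue}(iii) and \eqref{e:wall} now give
\begin{equation}\label{e:hairpin}
 H_t^2\le\frac{4B^2}{\kappa t}+CH_t^2\Rcal_t,\qquad\text{where}\quad
 \Rcal_t=\sum_{x:x_1\ge1}G_{V+t}(x^0,x)^2(1+x_1/r)^2 .
\end{equation}

\subsection{Step 3. Induction on the scale}

For $i\in\Z$, let $t_i=4^{-i}t_0$ and $N_i=1/t_i$.

\begin{lemma}\label{lem:error}
Let $j\ge1$, and suppose that $\kappa H_{t_i}\le16B2^i$ for $0\le i<j$. Then
\[
 \Rcal_{t_j}\le C\Big\|\sum_{n\ge k/64}p_n\Big\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $\alpha_i=c_12^{-i}/r$. By \eqref{e:wall}, $f_{t_i}\ge c2^{-i}/r$ for
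$0\le i<j$. By convexity we can therefore fix $c_1$, depending only on $B$ and
$d$, such that $\eps(\alpha_i)\le t_i/2$ for $0\le i\le j$. Let
$L_i(\alpha)=\sum_xG_{V+t_i}(x^0,x)e^{\alpha x_1}$. We first show that
\begin{equation}\label{e:L}
 L_i(0)+L_i(\alpha_i)\le C2^i/\kappa\qquad(0\le i\le j).
\end{equation}
For $i<j$, the transposed form of Lemma~\ref{lem:glue}(i) gives
$L_i(0)\le\chi(\kappa)(1+2\kappa H_{t_i})\le C2^i/\kappa$. For $1\le i\le j$ and
$0\le\alpha\le\alpha_i$, Lemma~\ref{lem:glue}(i) and \eqref{e:tilt} give
\[
 L_i(\alpha)\le(1+2t_{i-1}\chi(t_i,\alpha))L_{i-1}(\alpha)\le CL_{i-1}(\alpha).
\]
This bounds $L_j(0)$. Since $\alpha_i=\alpha_{i-1}/2$, it also gives
$L_i(\alpha_i)\le C(L_{i-1}(0)L_{i-1}(\alpha_{i-1}))^{1/2}$. Thus
$z_i=\kappa2^{-i}L_i(\alpha_i)$ obeys $z_i\le Cz_{i-1}^{1/2}$, while $z_0\le C$
by \eqref{e:tilt}. This proves \eqref{e:L}.

A walk from $x^0$ to $\{x_1\ge1\}$ has length greater than $k$. Let $i_0<0$ be
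the largest index with $N_{i_0}\le k$. On $\{x_1\ge1\}$ we write
$G_{V+t_j}(x^0,\cdot)=\sum_{i=i_0}^jD_i$, where $D_i$ comes from the lengths in
$[N_i,N_{i+1})$ for $i<j$, and $D_j$ from the lengths at least $N_j$. For the
walks which contribute to $D_i$ we have $w_{V+t_j}\le e^4w_{V+t_i}$.

Let $\ell(x)=1+x_1/r$. On $\{x_1\ge1\}$ we have $\ell^2\le C4^ie^{\alpha_ix_1}$
for $i\ge0$. By \eqref{e:L} when $i\ge0$, and by \eqref{e:tilt} with
$f=\alpha_0$ when $i<0$, it follows that
\begin{equation}\label{e:D1}
 \|D_i\ell^2\|_1\le C2^{i_+}N_i,\qquad L_i(0)\le C2^{-i_+}N_i .
\end{equation}
Let
\[
 W_i=\sum_{N_i/4\le n\le N_i/2}p_n,\qquad
 \theta_i=\Big\|\sum_{N_i/16\le n\le N_i/2}p_n\Big\|_2^2 .
\]
Cutting at a time in $[N_i/16,N_i/8]$ and averaging gives
$\|W_i\|_\infty\le C\theta_i/N_i$. Similarly, we cut off the last $n$ steps of a
walk in $D_i$ and average over $n\in[N_i/4,N_i/2]$, to obtain
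\begin{equation}\label{e:Dinf}
 \|D_i\|_\infty\le CN_i^{-1}L_i(0)\|W_i\|_\infty\le C2^{-i_+}\theta_i/N_i .
\end{equation}
By \eqref{e:D1} and \eqref{e:Dinf},
\[
 \Rcal_{t_j}\le2\sum_{i\le i'}\|D_i\ell^2\|_1\|D_{i'}\|_\infty
 \le C\sum_{i'\ge i_0}\theta_{i'} .
\]
Each $n$ occurs in at most two of the $\theta_{i'}$, and only if $n\ge k/64$.
This completes the proof.
\end{proof}

Since $G\in\ell^2$, the bound in Lemma~\ref{lem:error} tends to $0$ as
$r\to\infty$. We fix $r$ so large that this bound makes the last term of
\eqref{e:hairpin} at most $\frac12H_{t_j}^2$. The hypothesis of
Lemma~\ref{lem:error} holds for $j=1$, because $H_{t_0}\le2B/t_0$. Whenever it
holds for $j$, \eqref{e:hairpin} gives $\kappa H_{t_j}\le8B2^j$. It therefore
holds for all $j$. By \eqref{e:wall}, $1/f_{t_j}\le Cr2^j$, and hence
\[
 \eps(f_{t_j})/f_{t_j}^2\le Cr^2t_0\qquad\text{for all }j\ge0 .
\]
Since $f_{t_j}\to0$, this contradicts \eqref{e:super}, and
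Proposition~\ref{prop:bubble} is proved. \qed

\section{Proof of Proposition~\ref{prop:third}}\label{sec:third}

Let $d=4$, and assume \eqref{e:MF} and one of (B1--B3). Suppose, for a
contradiction, that $q(t)\to0$.

\subsection{Step 1. Labels of infinite walks}

View a uniform $n$-step walk from a uniformly chosen time, and let $P$ be a
subsequential limit of its law as $n\to\infty$. This is a measure on bi-infinite
walks $b$ with $b_0=0$. It is invariant under the shift
$(\theta b)_i=b_{i+1}-b_1$, and under the exchange of $b^+=(b_i)_{i\ge0}$ with
$b^-=(b_{-i})_{i\ge0}$. By cutting,
\begin{equation}\label{e:Pw}
 P(b[0,m]=\eta)\le A^2w(\eta).
\end{equation}
The entropy $\mathsf H_m$ of $m$ consecutive steps thus lies between
$m\log\mu-2\log A$ and $m\log\mu+\log A$. The mutual information of past and
future is therefore finite:
\begin{equation}\label{e:info}
 I(b^-;b^+)=\lim_{m\to\infty}(2\mathsf H_m-\mathsf H_{2m})\le4\log A .
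\end{equation}
In particular, the law of $(b^-,b^+)$ is absolutely continuous with respect to
the product of its marginals.

\begin{lemma}\label{lem:tail}
The $\sigma$-field $\Tcal=\bigcap_m\sigma(b_k:k\ge m)$ is purely atomic under
$P$.
\end{lemma}

\begin{proof}
Let $X_i=b_i-b_{i-1}$ and $\iota_m=I(X_1;b_m,X_{>m}\mid X_{\le0})$. This is
nonincreasing in $m$. By stationarity, the chain rule and \eqref{e:info},
\[
 \sum_{m=1}^n\iota_m=I(X_1,\dots,X_n;b_n,X_{>n}\mid X_{\le0})
 \le4\log(2n+1)+4\log A .
\]
Thus $\iota_m\to0$. It follows that, for each $i\ge1$, $\Tcal$ is conditionally
independent of $X_i$ given $X_{<i}$. For $D\in\Tcal$, the martingale
$P(D\mid X_{\le i})$, $i\ge0$, is therefore constant in $i$, and $D$ agrees
almost surely with an event determined by $b^-$. By \eqref{e:info}, every finite
$\Tcal$-measurable partition then has entropy at most $4\log A$. This excludes a
non-atomic part.
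\end{proof}

Let $\Omega$ be the space of one-sided infinite walks with arbitrary starting
point, with the measure $\mathbf m=\sum_{x\in\Z^4}\mathrm{Law}(x+b^+)$. Both
translations and the map $\sigma$ which deletes the first vertex preserve
$\mathbf m$. Call a measurable set $U\subset\Omega$ \emph{invariant} if
$\sigma^{-1}U=U$. In this case $\{x+b^+\in U\}\in\Tcal$ for every $x$.

For each $x$ and each atom $D$ of $\Tcal$, consider the smallest invariant set,
modulo null sets, which contains $\{x+b^+:b\in D\}$. It is an atom of the
invariant $\sigma$-field. By Lemma~\ref{lem:tail}, these countably many atoms
cover $\Omega$. We call them \emph{labels}, and write $\lambda(a)$ for the label
containing $a$. Translations permute the labels, and almost everywhere
\begin{equation}\label{e:label}
 \lambda(\sigma a)=\lambda(a),\qquad\lambda(x+a)=x+\lambda(a).
\end{equation}

\begin{lemma}\label{lem:differ}
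Almost surely, $\lambda(b^-)\ne\lambda(b^+)$.
\end{lemma}

\begin{proof}
The set $Z=\{(a,a'):|a\cap a'|<\infty\}$ is invariant in each variable. By
Fubini's theorem, it is either null or conull in each product of two labels.
Suppose that $\lambda(b^-)=\lambda(b^+)=\alpha$ with positive probability. Since
$(b^-,b^+)\in Z$, absolute continuity shows that $Z$ is conull in
$\alpha\times\alpha$.

Let $a$ be an independent copy of $b^+$. With positive probability, all of
$a,b^-,b^+$ have label $\alpha$, and then $a\cap b$ is finite. It contains $0$.
Hence there are fixed $s,i$ such that, with positive probability, $a_s=b_i$ is
the last vertex of $a$ on $b$. By stationarity of both walks, the event
$a\cap b=\{0\}$ has probability $\delta>0$. Now \eqref{e:Pw} gives
$s_*\ge\delta A^{-4}$. By Lemma~\ref{lem:bounded}(ii), this contradicts
$q(t)\to0$.
\end{proof}

\subsection{Step 2. Pieces}

Fix $\eps=10^{-3}$, and labels $\alpha\ne\beta$ such that
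$\{\lambda(b^-)=\alpha,\ \lambda(b^+)=\beta\}$ has positive probability. The
restriction of $P$ to this event has a density with respect to the product of the
laws of $b^-$ and $b^+$, and this density is an $L^1$ limit of its averages over
cylinders. We can therefore intersect the event with a cylinder to obtain an
event $E$ for which $P_E=P(\,\cdot\mid E)$ is within $\eps$, in total variation,
of a product measure. Then $P_E$ is within $3\eps$ of the product of its own two
marginals.

Every $\theta$-invariant event agrees almost surely with $\{b^+\in U\}$ for some
invariant $U$. Since $\lambda(b^+)$ is constant on $E$, the event $E$ lies in a
single atom $J$ of the $\theta$-invariant $\sigma$-field. The measure
$P(\,\cdot\mid J)$ is ergodic.

For large $N$, sample $b$ from $P$ and $n$ uniformly from $\{N,\dots,2N-1\}$, and
condition on $b\in E\cap\theta^{-n}E$. We call $b[0,n]$ an \emph{$N$-piece}, and
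denote its law by $Q_N$. By the $L^1$ ergodic theorem, as $N\to\infty$ the
conditioning event has probability tending to $P(E)P(E\mid J)>0$, and the
conditional laws of $b$ and of $\theta^nb$ both tend to $P_E$ in total variation.
Consequently there is a constant $\Lambda$ such that the following hold for all
large $N,N'$.
\begin{enumerate}[(P1)]
\item $Q_N(\eta)\le\Lambda N^{-1}w(\eta)$ for all $\eta$, by \eqref{e:Pw}.
\item The concatenation of an $N$-piece and an independent $N'$-piece is
self-avoiding with probability at least $1-4\eps$.
\item The endpoint of an $N$-piece lies in the group
$\mathbb L=\{x:x+\alpha=\alpha,\ x+\beta=\beta\}$, by \eqref{e:label}.
\end{enumerate}

Labels can be read locally, with few errors. Choose $\ell$ and a function
$\hat\lambda$ on $\ell$-step walks from $0$ such that
$P(\hat\lambda(b[0,\ell])\ne\lambda(b^+))\le P(J)/800$. Extend it by
$\hat\lambda(x+\eta)=x+\hat\lambda(\eta)$. Call a time $i$ in a piece $\eta$
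\emph{good} if $\ell\le i\le|\eta|-\ell$ and
\[
 \hat\lambda(\eta_i,\dots,\eta_{i+\ell})=\beta,\qquad
 \hat\lambda(\eta_i,\dots,\eta_{i-\ell})=\alpha .
\]
Call $\eta$ \emph{clean} if, for every $m\le|\eta|$, at most $m/200+m_1$ of the
times in $[0,m)$ are not good. By Birkhoff's theorem, the asymptotic frequency of
reading errors under $P_E$ is at most $1/400$. We can therefore fix $m_1$ so that
an $N$-piece is clean with probability at least $1-\eps$, for all large $N$.

\subsection{Step 3. Growing two arms with the same labels}

Let $N_j=L^jN_0$, where the integers $L\ge16$ and $N_0$ are chosen below. A
\emph{core} is a finite set $F\subset\Z^4$ with two marked points $x,x'\in F$. Its
\emph{extension to level $j$} is obtained by attaching independent $N_j$-pieces at
$x$ and $x'$, and moving the marks to their far ends. The extension is
\emph{proper} if the two attached pieces are disjoint and meet $F$ only at their
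starting points.

A core is \emph{$j$-open} if its extension to level $j+1$ is proper with
probability at least $\frac34$. Under (B1) or (B2), it is \emph{$j$-small} if
$|F|\le10N_j$. Under (B3), it is \emph{$j$-small} if $F$ lies in the ball of radius
$\rho R_{N_j}$ about $0$, with $\rho$ as in the next lemma.

\begin{lemma}\label{lem:extend}
There is $\rho$ such that the following holds if $L$ is large, and $N_0$ is large
depending on $L$. For every $j\ge0$ and every $j$-small core, the extension to level
$j+1$ is $(j+1)$-small and $(j+1)$-open with probability at least $0.9$.
\end{lemma}

\begin{proof}
Extend twice, first by $\eta,\eta'$ and then by $\xi,\xi'$. The second extension is
proper unless one of the following occurs:
\begin{enumerate}[(a)]
\item $\eta$ followed by $\xi$, or $\eta'$ followed by $\xi'$, is not self-avoiding;
\item $\xi$ or $\xi'$ meets $F$;
\item $\xi$ meets $\eta'\cup\xi'$, or $\xi'$ meets $\eta\cup\xi$.
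\end{enumerate}
By (P2), (a) has probability at most $8\eps$. We show that (b), (c) and the failure
of smallness each have probability at most $\eps$. By Markov's inequality, the first
extension then fails to be $(j+1)$-open with probability at most $40\eps$, and the
lemma follows.

\smallskip\noindent\emph{Case (B1) or (B2).}
Smallness is automatic. We claim that
\begin{equation}\label{e:spread}
 \sum_{n\ge N}p_n(x)\le C/N\qquad(x\in\Z^4,\ N\ge1).
\end{equation}
Under (B2) this is immediate from \eqref{e:MF}. Under (B1), let $D_i$ be as in
Section~\ref{sec:converse}. We split the sum at $|x|=2^{i/2}$ to get
$\sum_xD_{\le i}(x)^{3/2}\le C2^{i/2}$. Cutting into three parts, averaging, and
applying Young's inequality then gives
\[
 \|D_i\|_\infty\le C4^{-i}\|D_{\le i}\|_{3/2}^3\le C2^{-i},
\]
which implies \eqref{e:spread}.

By (P1) and \eqref{e:spread}, the displacement of $\eta$ takes any given value with
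probability at most $C\Lambda N_{j+1}^{-2}$. Also, the displacement of the first $s$
steps of $\xi$ has law at most $A\Lambda p_s$. We use the first bound for
$s\le N_{j+1}$ and the second for $s>N_{j+1}$. The expected number of visits of $\xi$
to a given point is then at most $C\Lambda/N_{j+1}$. Hence (b) has probability at most
$C\Lambda/L$.

For (c), condition on $\eta',\xi'$ and on the steps of $\xi$. For $\xi$ to meet
$\eta'\cup\xi'$, the displacement of $\eta$ must lie in a set of size at most
$|\eta'-\xi|+|\xi'-\xi|$. By (P1), the probability of (c) is thus at most
\[
 C\Lambda^3N_{j+1}^{-4}\sum_{m,n\le2N_{j+2}}v(m,n).
\]
By Lemma~\ref{lem:bounded}(iii), for fixed $L$ this tends to $0$ as $N_0\to\infty$,
uniformly in $j$.

\smallskip\noindent\emph{Case (B3).}
Let $W$ be a standard Brownian motion in $\R^4$. We first note that
$R_m/R_n\to\sqrt u$ whenever $n\to\infty$ with $m\le n$ and $m/n\to u>0$. Indeed, the
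first $m$ steps of a uniform $n$-step walk have law at most $A^2$ times the uniform
law. By tightness, $R_n/R_m$ is bounded. If $z$ is one of its limit points, then the
law of $z\sqrt u\,W$ is absolutely continuous with respect to that of $W$, so
$z\sqrt u=1$.

Fix $L$, and consider any sequence of small cores along which $N=N_{j+1}\to\infty$.
Rescale time by $N$ and space by $R_N$. Along a subsequence, the marked points converge
and the four pieces converge in law. By (P1) and (B3), the limiting law of each piece
is at most $A\Lambda$ times that of a Brownian motion run for an independent uniform
time. This time lies in $[1,2]$ for $\eta,\eta'$, and in $[L,2L]$ for $\xi,\xi'$. In the
limit, the core lies in the ball of radius $\rho L^{-1/2}\le\rho/4$.

The limiting probability that smallness fails is at most
$2A\Lambda\,\mathbb P(\sup_{u\le2}|W_u|\ge\rho/2)$. We choose $\rho$, independently of
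$L$, to make this less than $\eps$. The limiting probability of (b) is at most
$2(A\Lambda)^2\,\mathbb P(\inf_{u\ge1}|W_u|\le2\rho L^{-1/2})$, which is less than $\eps$
for large $L$. Finally, (c) is a closed event. Its limiting probability is $0$, because
two independent Brownian motions in $\R^4$ almost surely do not intersect, except at a
common starting point \cite[Theorem~9.1]{MP10}. Since the sequence was arbitrary, the
three bounds hold uniformly once $N_0$ is large.
\end{proof}

\subsection{Step 4. Counting the reversals}

Fix $L>2\Lambda^2$ and $N_0\ge200m_1$, large enough for Lemma~\ref{lem:extend}. The
lemma, applied to the core $\{0\}$, provides a connected core which is $1$-small and
$1$-open. Its marked points lie in $\mathbb L$ by (P3), and they are distinct by
openness. We replace its set $F$ by a walk $\zeta\subset F$ joining the marked points.
This preserves smallness and openness.

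Now extend $\zeta$ successively to levels $2,\dots,j$. Call a stage successful if the
extension is proper, both pieces are clean, and the new core is small and open. Given
success so far, each stage succeeds with probability at least
$\frac34-0.1-2\eps\ge\frac12$. All stages therefore succeed with probability at least
$2^{-j}$. In that case we obtain a walk consisting of a reversed arm, then $\zeta$, then
a second arm. Each arm has length in $[N_j,4N_j]$. Let $\omega\in\Scal$ be the translate
of this walk which starts at $0$, and let $s$ be the length of its first arm.

We claim that $\omega$ determines $s$ up to a bounded error. Let
$\hat\lambda_i=\hat\lambda(\omega_i,\dots,\omega_{i+\ell})$, where an undefined value
counts as different from every label. By (P3), cleanness and $N_0\ge200m_1$, there are
labels $\alpha'\ne\beta'$, obtained from $\alpha,\beta$ by a common translation, such that
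\begin{align}
 \#\{i\in(s-m,s]:\hat\lambda_i\ne\alpha'\}&\le m/100+m_1,\label{e:left}\\
 \#\{i\in[s+|\zeta|,s+|\zeta|+m):\hat\lambda_i\ne\beta'\}&\le m/100+m_1,\label{e:right}
\end{align}
for all $m$ up to the length of the relevant arm. Suppose that the same $\omega$ also
arises with $s'>s$ and labels $\alpha'',\beta''$. By \eqref{e:left}, at most
$8N_j/100+2m_1<s$ times in $(0,s]$ have $\hat\lambda_i\ne\alpha'$ or
$\hat\lambda_i\ne\alpha''$. Hence $\alpha''=\alpha'\ne\beta'$. Every time in
$[s+|\zeta|,s')$ is therefore an error either in \eqref{e:right} for $s$ or in
\eqref{e:left} for $s'$. Thus
\[
 s'-s-|\zeta|\le(s'-s)/50+2m_1,
\]
so $s'-s\le2|\zeta|+4m_1$. This proves the claim.

Given $\omega$ and $s$, the pieces are determined by the lengths of those of levels
$2,\dots,j-1$. There are at most $\prod_{i=2}^{j-1}N_i^2$ choices for these lengths. By
(P1), each resulting sequence of pieces has probability at most
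$\mu^{|\zeta|}w(\omega)\prod_{i=2}^j(\Lambda/N_i)^2$. We sum over $\omega$ and use
\eqref{e:MF}, to obtain
\[
 2^{-j}\le C\Lambda^{2j}N_j^{-2}\sum_{n\le8N_j+|\zeta|}a_n\le C(\Lambda^2/L)^j,
\]
with $C$ independent of $j$. Since $L>2\Lambda^2$, this is false for large $j$. The
contradiction proves Proposition~\ref{prop:third}. \qed

\end{document}
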